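\documentclass[a4paper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,tikz}

\newcommand{\vs}{\mathbf{s}}
\newcommand{\vt}{\mathbf{t}}
\newcommand{\vp}{\mathbf{p}}
\newcommand{\vq}{\mathbf{q}}
\newcommand{\dir}{\mathbf{d}}
\newcommand{\bd}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\opt}{\mathrm{OPT}}
\DeclareMathOperator{\diam}{diam}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\title{The Complexity of Paths of Bounded Curvature in a Simple Polygon}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  Let $P$ be a simple polygon with $n$ vertices, in which a vehicle that
  cannot reverse and has turning radius at least one must travel between two
  given configurations. We show that if this is possible at all, then it is
  possible along $O(n^2)$ line segments and unit circle arcs, on a path that
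  is only $O(n)$ longer than the shortest one. Together with two algorithms
  of Backer and Kirkpatrick, this leads to a polynomial-time algorithm that
  decides reachability exactly, and to a fully polynomial approximation
  scheme for the shortest path. We also prove that computing the shortest
  path exactly is NP-hard, even if $P$ is orthogonal and monotone.
\end{abstract}

\section{Introduction}

A car cannot turn on the spot, and so a route that is good enough for a
pedestrian may be useless to a driver. The standard model of this difficulty
is a point that moves forward along a curve of curvature at most one. Its
state is a \emph{configuration}, consisting of a position and a heading.

Given two configurations in a polygonal environment, one can ask whether a
path joins them, and how long the shortest such path is. In this paper we
study both questions when the environment is a simple polygon. Without the
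curvature bound, the first question is trivial there and the second is
classical. With it, the complexity of both has, to our knowledge, remained
open.

Dubins~\cite{dubins} showed that in the empty plane a shortest path needs
only three \emph{pieces}, where a piece is a segment or a unit circle arc.
Among polygonal obstacles, Fortune and Wilfong~\cite{fw} decide reachability
in exponential time and space. Backer and Kirkpatrick~\cite{bk07} find a path
in time polynomial in the input size and in the number of pieces of the
simplest path. As Backer~\cite{backer} points out, no bound on this number
was known for general environments. Reif and Wang~\cite{rw} proved that the
shortest path problem is NP-hard. Kirkpatrick, Kostitsyna and
Polishchuk~\cite{kkp} gave another proof, and showed that it is also NP-hard
to decide whether there is a path without self-intersections. These
reductions use polygons with holes. Early approximation
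algorithms~\cite{jc,aw} compete only with paths that survive a small
perturbation. Backer and Kirkpatrick~\cite{bk08} removed this restriction,
but their running time is polynomial in the \emph{length} of the path, which
can be exponential in the input size.

Polynomial bounds are known in special situations. Agarwal et
al.~\cite{convex} compute shortest paths in a \emph{convex} polygon in
$O(n^2\log n)$ time, and Boissonnat and Lazard~\cite{bl} handle obstacles
whose own curvature is bounded by one. In a simple polygon, Boissonnat et
al.~\cite{bgkl} search in $O(n^4)$ time for a path that is itself convex and
simple. Bereg and Kirkpatrick~\cite{bereg} determine how wide a corridor must
be to guarantee a traversal.

Our starting point is the work of Ahn, Cheong, Matou\v{s}ek and
Vigneron~\cite{acmv}, who describe the points reachable in a convex polygon
and show that five pieces suffice to reach each of them. Their method is to
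extend a path until it closes a loop, and to find a unit disk inside the loop
by a theorem of Pestov and Ionin~\cite{pi}. The disk lies in the polygon, and
for this conclusion it is enough that the polygon has no holes. We use it to
show that a shortest path in a simple polygon can have only $O(n)$ pieces
before it passes a place where the vehicle can drive a full circle. Such
places fall into $O(n)$ classes, and travel within a class is easy.

We obtain the following results. In a simple $n$-gon, every reachable
configuration can be reached with $O(n^2)$ pieces, at an additional length of
$O(n)$. Reachability can therefore be decided in polynomial time. A
$(1+\eps)$-approximate shortest path can be found in time polynomial in the
input size and $1/\eps$, with no assumption on the clearance or the length of
the path. Finally, the exact shortest path problem is NP-hard already for
monotone orthogonal polygons, and $1/\eps$ cannot be replaced by
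$\log(1/\eps)$ unless $\mathrm{P}=\mathrm{NP}$.

\section{Terminology and basic lemmas}

Throughout, $P$ is a simple polygon with $n$ vertices, regarded as a closed
set. A \emph{path} is a $C^1$ curve $\gamma$, parameterized by arc length,
whose direction angle is a $1$-Lipschitz function of the parameter. We refer
to the parameter as \emph{time}. Paths may intersect themselves, and they lie
in $P$ unless we say otherwise. A \emph{configuration} is a pair
$\vp=(p,\dir)$ of a point and a unit vector; the configuration of $\gamma$ at
time $\tau$ is $(\gamma(\tau),\gamma'(\tau))$. A \emph{piece} is a line
segment or an arc of radius one and length at most~$2\pi$.

Two disks of radius one are tangent to a configuration, its \emph{left disk}
and its \emph{right disk}. The configuration is \emph{free} if at least one
of them is contained in~$P$.

The input consists of $P$ and two configurations $\vs$ and $\vt$. Points are
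given by rational coordinates, and directions by rational vectors that need
not be normalized. Each of these numbers has at most $m$ bits. Since the
vertices are distinct, $n\le 2^{O(m)}$. We write $\opt$ for the length of a
shortest path from $\vs$ to~$\vt$.

\paragraph{Shortest paths.}
A \emph{Dubins path} has at most three pieces, of type arc--segment--arc or
arc--arc--arc. The following is due to Jacobs and Canny~\cite{jc}; see
also~\cite{fw,convex}.

\begin{lemma}[Jacobs--Canny]\label{l:jc}
  If there is a path from $\vs$ to $\vt$, then there is a shortest one that
  consists of finitely many Dubins paths, joined at points of~$\bd P$.
\end{lemma}

\paragraph{Two subroutines.}
We use two algorithms of Backer and Kirkpatrick. Part~(i) below is
from~\cite{bk07}, in the form stated in~\cite{backer}, and part~(ii) is
from~\cite{bk08}.

\begin{lemma}[Backer--Kirkpatrick]\label{l:bk}
  Consider two configurations in a polygonal environment with $n$ vertices,
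  given with $m$ bits of precision.
  \begin{itemize}
  \item[(i)] Given $k$, in time polynomial in $n$, $m$ and $k$ one can either
    list the pieces of a path joining them, or verify that no path with at
    most $k$ pieces does so.
  \item[(ii)] Given $\ell$ and $\eps>0$, in time polynomial in $n$, $m$,
    $\ell$ and $1/\eps$ one can either construct a path joining them that is
    at most $1+\eps$ times as long as the shortest one, or verify that every
    path joining them is longer than~$\ell$.
  \end{itemize}
\end{lemma}

Our upper bounds on running times are meant in the model of computation of
these two algorithms, and we make no claim of our own about the bit
complexity of their arithmetic. All our other steps, including the hardness
reduction, take polynomial time on a Turing machine.

\paragraph{Loops.}
A \emph{loop} is a path of positive length that ends at its starting point
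and has no other self-intersection. It may have a corner at this point, its
\emph{base point}. We need the theorem of Pestov and Ionin~\cite{pi} in the
form given by Ahn et al.~\cite[Lemma~1]{acmv}.

\begin{lemma}[Pestov--Ionin]\label{l:pi}
  The closed region bounded by a loop contains a disk of radius one.
\end{lemma}

As in~\cite{acmv}, we translate this disk until it is blocked. A suitable
choice of direction keeps the point of contact away from a given segment.

\begin{lemma}\label{l:loop}
  Let $\Gamma$ be a loop in $P$, and let $\sigma\subset\Gamma$ be a line
  segment, possibly of length zero, that contains the base point. Then
  $\Gamma$ has a free configuration at a point outside~$\sigma$.
\end{lemma}
\begin{proof}
  Let $R$ be the closed region bounded by $\Gamma$. As $P$ has no holes,
  $R\subset P$. Lemma~\ref{l:pi} gives a unit disk $D\subset R$, with center
  $c$, say. Its interior misses the convex set $\sigma$, so there is a unit
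  vector $\nu$ with $(x-c)\cdot\nu\le-1$ for all $x\in\sigma$.

  Move $D$ in direction $\nu$ for as long as it stays in $R$, and let $D'$ be
  its final position. The closed semicircle of $\bd D'$ facing direction
  $\nu$ contains a point $z$ of $\Gamma$, for otherwise a neighborhood of
  this semicircle would lie in $R$ and the disk could move on. Since
  $(z-c)\cdot\nu\ge0$, we have $z\notin\sigma$. Thus $\Gamma$ is
  differentiable at $z$. It does not enter the interior of $D'$, so it is
  tangent to $D'$ at~$z$.
\end{proof}

\paragraph{Cells.}
Let $F$ be the compact set of centers of unit disks contained in $P$. (These
disks form the \emph{filling} of~\cite{acmv}.) A \emph{cell} is a set
\[
  \{(x,y) : x_0\le x\le x_1,\ f(x)\le y\le g(x)\},
\]
where $x_0\le x_1$ and $f\le g$, the graph of $f$ lies on a line or on the
upper half of a unit circle, and the graph of $g$ lies on a line or on the
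lower half of a unit circle. In particular, points and segments are cells.

\begin{lemma}\label{l:cells}
  The set $F$ is a union of $O(n)$ cells.
\end{lemma}
\begin{proof}
  This is the usual vertical decomposition. Every point of $\bd F$ has
  distance one from $\bd P$. The Voronoi diagram of the edges and reflex
  vertices of $P$ has $O(n)$ straight or parabolic edges
  inside~$P$~\cite{csw}. Along each of them, the distance to $\bd P$ is
  constant or takes the value one at most twice. Within a Voronoi region, the
  points at distance one lie on a line, or on the unit circle around a
  vertex. So $\bd F$ consists of $O(n)$ points, segments and unit circle
  arcs, meeting only at endpoints, and along each arc the set $F$ occupies
  the outer side of the circle.

  Split the arcs where their tangent is vertical, and draw through every
  endpoint the maximal vertical segment in $F$. This cuts the interior of $F$
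  into $O(n)$ regions whose closures are cells. What remains of $F$ is
  covered by $O(n)$ points and segments.
\end{proof}

For each of these cells, the configurations whose left disk is centered in
the cell form a \emph{class}, and so do those whose right disk is centered in
it. There are $O(n)$ classes, they are closed sets, and their union is the
set of free configurations.

\begin{lemma}\label{l:class}
  If $\vp=(p,\dir)$ and $\vp'=(p',\dir')$ belong to the same class, then some
  path from $\vp$ to $\vp'$ has at most $11$ pieces and length at most
  $|pp'|+44$.
\end{lemma}
\begin{proof}
  By symmetry, suppose that the centers $c$ and $c'$ of the two left disks
  lie in one cell, bounded by $f$ and $g$. We first join $c$ to $c'$ inside
  the cell by a polygonal line with at most five links and length at most
  $|cc'|+4$.

  If $c$ and $c'$ have the same abscissa, one link is enough. Otherwise,
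  restrict $f$ and $g$ to the interval between the two abscissas, and let
  $\lambda$ be the affine function whose graph contains $c$ and $c'$. At both
  ends of the interval $f\le\lambda$. Either $f$ is affine or its values
  differ by at most one, so $f\le\lambda+1$ throughout. Similarly
  $g\ge\lambda-1$. Since $f$ is concave, $g$ is convex and $f\le g$, there is
  an affine function $\mu$ with $f\le\mu\le g$. Then
  \[
    h=\max\{\lambda-1,\ \min\{\mu,\lambda+1\}\}
  \]
  satisfies $f\le h\le g$, and its graph has at most three links. We attach
  $c$ and $c'$ to it by vertical links. As $h-\lambda$ is monotone with
  values in $[-1,1]$, the total length is at most $|cc'|+4$.

  Now start at $\vp$ and circle counterclockwise around $c$ until the heading
  equals the direction of the first link. Go straight for the length of this
  link, circle counterclockwise around its endpoint, and continue in this way
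  until $\vp'$ is reached on the circle around $c'$. The center of the left
  disk stays in $F$, so the path stays in $P$. It has at most five segments
  and six arcs, and its length is at most
  $|cc'|+4+12\pi\le|pp'|+6+12\pi<|pp'|+44$.
\end{proof}

\section{Quadratically many pieces suffice}

In this section we assume that $\vt$ is reachable from $\vs$, and we let
$\gamma$ be the shortest path given by Lemma~\ref{l:jc}. We first consider a
stretch of $\gamma$ without free configurations.

\begin{lemma}\label{l:confined}
  Let $J$ be an open time interval during which no configuration of $\gamma$
  is free. Then the restriction of $\gamma$ to the closure of $J$ consists of
  at most $11n+3$ pieces.
\end{lemma}
\begin{proof}
  We first show that $\gamma$ is injective on $J$. If not, take a subpath
  within $J$ that returns to its starting point. Paths of length less than
  $\pi$ are injective, so by compactness this subpath contains a shortest
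  closed subpath of positive length. That one is a loop, and
  Lemma~\ref{l:loop} yields a free configuration, a contradiction. In
  particular, each vertex of $P$ is visited at most once during~$J$.

  Whenever $\gamma$ is in the relative interior of an edge $e$ during $J$,
  its heading is one of the two directions along $e$. Fix $e$ and such a
  direction $\dir$, and let $\tau<\tau'$ be two times in $J$ at which this
  happens. Put $p=\gamma(\tau)$ and $q=\gamma(\tau')$.

  Suppose that $q$ lies behind $p$ with respect to $\dir$. We extend
  $\gamma[\tau,\tau']$ from $q$ in direction $\dir$ until it first meets
  itself, at a point $p'=\gamma(\rho)$ with $\tau\le\rho<\tau'$. This happens
  at $p$ at the latest. A first such point exists because $\gamma$ is
  injective and arrives at $q$ from behind. Now $\gamma[\rho,\tau']$ followed
  by the segment $qp'\subset e$ is a loop with base point $p'$.
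  Lemma~\ref{l:loop}, with $\sigma=qp'$, gives a free configuration of
  $\gamma$ during $J$, which is impossible.

  So $q$ lies ahead of $p$. The segment $pq$ is then a path from $(p,\dir)$
  to $(q,\dir)$, and since $\gamma$ is shortest, $\gamma[\tau,\tau']$ is this
  segment. Hence the times belonging to $e$ and $\dir$ form a single
  interval, on which $\gamma$ is straight.

  The times in $J$ at which $\gamma$ touches $\bd P$ thus consist of at most
  $n$ instants and $2n$ straight stretches. They leave at most $3n+1$
  intervals. On each of these, $\gamma$ avoids $\bd P$ and is therefore part
  of one Dubins path. The total is at most $2n+3(3n+1)$ pieces.
\end{proof}

\begin{prop}\label{p:pieces}
  If $\vt$ is reachable from $\vs$ in a simple polygon with $n$ vertices,
  then it is reachable by a path with $O(n^2)$ pieces and length at most
  $\opt+O(n)$.
\end{prop}
\begin{proof}
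  Let $N=O(n)$ be the number of classes, all initially unused. We scan
  $\gamma$ from the start. Let $\tau$ be the first time, not earlier than the
  current time, at which the configuration of $\gamma$ lies in an unused
  class. Let $\tau'$ be the last time at which it lies in that same class.
  We replace $\gamma[\tau,\tau']$ by the path of Lemma~\ref{l:class}, mark the
  class as used, and resume the scan at $\tau'$. The scan stops when no unused
  class occurs any more. First and last times exist because classes are
  closed.

  There are at most $N$ replacements, and each adds at most $44$ to the
  length. A used class never occurs after the current time. So none of the at
  most $N+1$ remaining subpaths has a free configuration, except possibly at
  its ends. By Lemma~\ref{l:confined}, the new path has at most
  $11N+(N+1)(11n+3)$ pieces.
\end{proof}

From now on, $K$ denotes an integer, a fixed multiple of $n^2$, that bounds
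both the number of pieces and the additional length in
Proposition~\ref{p:pieces}. Note that $\opt\le K(\diam P+2\pi)$.

\section{Paths through portals}

Lemma~\ref{l:bk}(ii) approximates short paths. A long path with few pieces
spends nearly all its length on long segments. We show that these segments
can be forced through a small set of configurations, so that the maneuvers
between them can be planned independently.

Fix an integer $\Delta\ge1$, and consider the grid formed by the lines
$x=i\Delta$ and $y=j\Delta$, for integers $i$ and $j$. A \emph{portal} is a
configuration $(q,\dir)$ of one of two kinds. Either $q$ is a grid point in
$P$ and $\dir$ is parallel to an axis, or $q$ is a point where an edge of $P$
crosses a grid line and $\dir$ is parallel to that edge.

\begin{lemma}\label{l:portal}
  Let $B$ be an open disk with center $z$ and radius $20\Delta$ that contains
  no vertex of $P$. Let $\sigma\subset P$ be a directed segment containing a
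  diameter of $B$, and let $a$ and $a'$ be the points of $\sigma$ at distance
  $10\Delta$ before and after $z$. Then there is a portal $(q,\dir)$ with
  $|qz|\le4\Delta$ and the following property. If we replace $aa'$ by the
  polygonal line $a\,b\,b'a'$, where $b=q-2\dir$ and $b'=q+2\dir$, and round
  the four corners by unit circle arcs, then $\sigma$ becomes a path in $P$
  through the portal.
\end{lemma}
\begin{proof}
  The edges that meet $B$ cross it in pairwise disjoint chords, so the
  component $W$ of $P\cap B$ containing $z$ is convex. We find a portal with
  $|qz|\le4\Delta$ and $b,b'\in W$, whose direction makes an angle of at most
  $\pi/4$ with~$\sigma$.

  If $z$ has distance more than $3\Delta$ from $\bd P$, take a grid point
  nearest to $z$, with the axis direction closest to that of $\sigma$. Then
  $b$ and $b'$ are within $3\Delta$ of $z$, and so they lie in $W$.

  Otherwise, a point of $\bd P$ nearest to $z$ lies on an edge $e$ whose chord
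  bounds $W$. The diameter $\sigma\cap B$ lies in $W$, and hence on one side
  of this chord. So the angle between the lines of $e$ and $\sigma$ has sine
  at most $3/20$. The line of $e$ crosses the grid at intervals of at most
  $\sqrt2\,\Delta$, so $e$ carries a portal with $|qz|\le4\Delta$ and a
  suitable direction. The points $b$ and $b'$ lie on the chord, and hence
  in~$W$.

  In both cases $b$ and $b'$ are within $6\Delta$ of $z$. The links $ab$ and
  $b'a'$ therefore have length at least $4$, and make an angle of at most
  $\arcsin(3/5)<\pi/4$ with $\sigma$. So every corner turns by at most
  $\pi/2$, and rounding it uses at most one unit of each incident link. The
  arcs do not overlap and do not reach $q$. They stay in $W$ by convexity.
\end{proof}

\begin{prop}\label{p:graph}
  There is a polynomial $M=M(n,m)\ge1$ with the following property. Given
  $0<\eps\le1$ and an integer $\Delta$ with
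  $1\le\Delta\le K(\diam P+2\pi)$, we can construct, in time polynomial in
  $n$, $m$ and $1/\eps$, a directed graph $G_\Delta$ with integer weights,
  whose nodes are configurations and include $\vs$ and $\vt$, such that:
  \begin{itemize}
  \item[(i)] Every edge comes with a path in $P$ between its two nodes, whose
    length is at most the weight of the edge.
  \item[(ii)] If $\opt\le2M\Delta/\eps$, then $G_\Delta$ contains a walk from
    $\vs$ to $\vt$ of weight at most $\opt+M\Delta$.
  \end{itemize}
\end{prop}
\begin{proof}
  Put $\Lambda=40(n+1)\Delta$. We first describe two ways of creating an edge
  from $\vq=(q,\dir)$ to $\vq'=(q',\dir')$, where each of these is a portal,
  $\vs$ or~$\vt$.

  A \emph{transfer} from $\vq$ to $\vq'$ is a path with at most nine pieces
  whose segments have total length at most $|qq'|+24\Delta$. If one exists,
  we create an edge of weight $\lceil|qq'|\rceil+81\Delta$. This bounds its
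  length, as $18\pi<57$. Using a triangulation of $P$, the transfers with a
  given sequence of piece types are described by a first-order formula over
  the reals with $O(1)$ variables and $O(n)$ polynomials of bounded degree.
  So we can find a transfer, or learn that there is none, in polynomial
  time~\cite{bpr}.

  For a \emph{local edge}, choose an axis-parallel rectangle $Q$ with integer
  corners and diameter at most $7K\Lambda$ that contains the disk of radius
  $2K\Lambda$ around $q$. There is enough room to keep the vertices of $P$ off
  $\bd Q$ and the corners of $Q$ off $\bd P$, so that the components of
  $P\cap Q$ are simple polygons. If $q$ and $q'$ lie in the same component, we
  apply Lemma~\ref{l:bk}(i) to this component, with $k=K+8$. All these
  instances have $O(n)$ vertices and $O(m)$-bit coordinates. So a polynomial
  $T=T(n,m)$, independent of $\Delta$ and $\eps$, bounds the running time and
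  hence the number of pieces of a returned path. Each piece has length at most
  $7K\Lambda$. If a path is returned, we create an edge of weight
  $7K\Lambda T$.

  We now set
  \[
    M=83K+280\,K(K+1)(n+1)\,T .
  \]
  The nodes of $G_\Delta$ are $\vs$, $\vt$, and the portals within distance
  $3M\Delta/\eps$ of the starting point. There are $O((M/\eps)^2+nM/\eps)$ of
  them, and we try both kinds of edge for every ordered pair. The time bound
  and~(i) follow.

  To prove~(ii), take a path from $\vs$ to $\vt$ with at most $K$ pieces and
  length at most $\opt+K$. Call a segment $\sigma$ of this path \emph{long} if
  $|\sigma|\ge2\Lambda$. The first $\Lambda$ units of a long segment contain
  diameters of $n+1$ disjoint open disks of radius $20\Delta$, and one of
  these disks contains no vertex. The same holds for the last $\Lambda$ units.
  Let $z$ and $z'$ be the centers of two such disks. We apply
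  Lemma~\ref{l:portal} to both, and obtain portals $\vq$ and $\vq'$. Between
  them, the modified path has at most nine pieces, and its length is at most
  \[
    (2+16\Delta)+(|zz'|-20\Delta)+(16\Delta+2)
    \le|zz'|+16\Delta\le|qq'|+24\Delta .
  \]
  So it is a transfer. Since $|qq'|\le|zz'|+8\Delta\le|\sigma|$, the
  corresponding edge has weight at most $|\sigma|+82\Delta$. Both portals are
  nodes of $G_\Delta$, because their distance from the starting point is at
  most $\opt+K+4\Delta\le3M\Delta/\eps$.

  Do this for all long segments, and remove the transfers. At most $K+1$
  subpaths remain. Each consists of original pieces, all shorter than
  $2\Lambda$, and of at most two modified ends of long segments, each having
  at most five pieces and length at most $\Lambda$. So each subpath has at
  most $K+8$ pieces and length at most $2K\Lambda$. It stays in the rectangle
  chosen for its first node, and so there is a local edge from its first node
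  to its last. We have found a walk of weight at most
  \[
    (\opt+K)+82K\Delta+(K+1)\cdot7K\Lambda T\le\opt+M\Delta .\qedhere
  \]
\end{proof}

\section{Paths in a serpentine}

We turn to the lower bound. On a road with hairpin bends, a vehicle that
swings out by an extra distance $u$ in one bend travels about $2u$ farther,
and ends up about $u^2/2$ lower. If the target lies slightly too low, the
vehicle has to decide in which bends to pay for the missing height. As in
Sahni's hardness proof for quadratic programming~\cite{sahni}, the convexity
of $u^2$ makes each decision a binary one. The next lemma shows that no path
can do better than this trade-off.

\begin{lemma}\label{l:swerve}
  Consider a path of length $\ell$ in the plane whose tangent is vertical at
  both ends. Suppose that its endpoints have horizontal distance $2+w$, where
  $w\ge0$, and let $h$ be its gain in height. Then $\ell\ge\pi+w$. If
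  $\ell\le\pi+\xi$ with $\xi\le1/4$, then $h\le2+3\sqrt\xi$. If in addition
  $h\ge1$, then $h\ge\sqrt{4-w^2}$.
\end{lemma}
\begin{proof}
  By symmetry, the path ends to the right of its starting point. Write it as
  $(x(\tau),y(\tau))$, and put $X(\tau)=\sin\min\{\tau,\ell-\tau,\pi/2\}$. The
  curvature bound gives $|x'|\le X$. The integral of $X$ is less than $2$ if
  $\ell<\pi$, and equals $2+\ell-\pi$ otherwise. Hence $\ell\ge\pi+w$.

  Let $\ell\le\pi+\xi$, so that $\int(X-x')=\ell-\pi-w\le\xi$. We have
  \[
    |y'|=\sqrt{1-x'^2}\le\sqrt{1-X^2}+\sqrt{2(X-x')} .
  \]
  The first term on the right integrates to $2$. By the Cauchy--Schwarz
  inequality, the second integrates to at most $\sqrt{2\ell\xi}\le3\sqrt\xi$.

  Now let $h\ge1$. If the heading at one end were downward, the path would
  lose at least one unit of height during the $\pi/2$ units of time next to
  this end, and so $h\le-1+(\ell-\pi/2)<1$. Thus both headings are upward.
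  Write the tangent as $(\sin\psi,\cos\psi)$, where $\psi$ is $1$-Lipschitz
  and $\psi(0)=0$. As $\ell<2\pi$, we have $\psi(\ell)=0$, and any two values
  of $\psi$ differ by at most $\ell/2<\pi$. Let $\psi^*$ be the maximum of
  $\psi$, and let $\nu=(-\cos\psi^*,\sin\psi^*)$. Then
  $\sin(\psi^*-\psi)\ge0$, and since $\psi$ runs from $0$ to $\psi^*$ and
  back,
  \[
    (2+w,h)\cdot\nu=\int_0^\ell\sin(\psi^*-\psi)\,d\tau
    \ge\int_0^\ell\sin(\psi^*-\psi)\,|\psi'|\,d\tau
    \ge2(1-\cos\psi^*).
  \]
  This says that $(w,h)\cdot\nu\ge2$, and so $w^2+h^2\ge4$.
\end{proof}

\paragraph{The construction.}
An instance of the NP-complete problem \textsc{Partition}~\cite{karp}
consists of positive integers $a_1,\dots,a_r$, where $r\ge2$. A
\emph{solution} is a choice of $z_i\in\{-a_i,a_i\}$ with $\sum z_i=0$. Put
\[
  A=\sum a_i,\qquad \delta=\frac1{1000A^4},\qquad
  H=4r-\frac{\delta^2}2\Bigl(rA^2+\sum a_i^2\Bigr),\qquad
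  L=2\pi r+2\delta rA ,
\]
and note that $r\le A$ and $a_i\le A-1$. We take the union of the rectangles
\[
  R_i=[0,\,2+\delta(A+a_i)]\times[4i-4,\,4i],\qquad 1\le i\le r,
\]
and remove the open \emph{slots}
\begin{align*}
  &\{(x,y): x<2+\delta(A-a_i)-\delta^2,\ |y-(4i-2)|<\delta^2\},
    &&1\le i\le r,\\
  &\{(x,y): x>\delta^2,\ |y-4i|<\delta^2\}, &&1\le i<r .
\end{align*}
The result is a simple orthogonal polygon $P$ with $8r$ vertices, which every
horizontal line meets in an interval (Figure~\ref{f:serpentine}). The
configurations $\vs$ and $\vt$ are at $(0,0)$ and $(0,H)$, both heading
upward. We will use the elementary estimates
\begin{equation}\label{e:taylor}
  4-\frac{u^2}2-\frac{u^4}8\le2\sqrt{4-u^2}\le4-\frac{u^2}2,
  \qquad 4\arcsin\frac u2\le2u+\frac{u^3}2
  \qquad(0\le u\le2).
\end{equation}

\begin{figure}[htb]
  \centering
  \begin{tikzpicture}[scale=0.65]
    \draw[fill=black!8] (0,0)--(2.5,0)--(2.5,3.93)--(0.15,3.93)--(0.15,4.07)
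      --(2.4,4.07)--(2.4,8)--(0,8)--(0,6.07)--(2.18,6.07)--(2.18,5.93)
      --(0,5.93)--(0,2.07)--(2.08,2.07)--(2.08,1.93)--(0,1.93)--cycle;
    \draw[thick,->] (0,0) arc(180:75.52:1) arc(-104.48:104.48:1)
      arc(284.48:82.82:1) arc(-97.18:97.18:1) arc(277.18:180:1);
    \node[left] at (0,0) {$\vs$};
    \node[left] at (0,7.84) {$\vt$};
    \node[right] at (2.6,2) {$R_1$};
    \node[right] at (2.6,6) {$R_2$};
  \end{tikzpicture}
  \caption{The polygon for $r=2$, not to scale. The path takes the bend in
    $R_1$ on the outside and the bend in $R_2$ on the inside.}
  \label{f:serpentine}
\end{figure}

\begin{lemma}\label{l:yes}
  If the instance has a solution, then $\opt\le L+\delta^2$.
\end{lemma}
\begin{proof}
  Put $u_i=\delta(A+z_i)$. Then $0<u_i\le2A\delta$, and
  \[
    \sum u_i=\delta rA,\qquad
    \sum u_i^2=\delta^2\Bigl(rA^2+\sum a_i^2\Bigr).
  \]
  Let $y_0=0$ and $y_i=y_{i-1}+2\sqrt{4-u_i^2}$. Let $C_{2i}$ be the unit
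  circle centered at $(1,y_i)$, and let $C_{2i-1}$ be the unit circle centered
  at $(1+u_i,(y_{i-1}+y_i)/2)$. Consecutive circles touch. Our path starts at
  $\vs$ on $C_0$, and changes circles at the touching points. It runs
  clockwise along the left side of the even circles and counterclockwise along
  the right side of the odd ones, until it arrives at $(0,y_r)$ heading
  upward. By~\eqref{e:taylor}, we have $0\le H-y_r\le\sum u_i^4/8$, and we
  finish with a vertical segment. The length is
  \[
    \sum\Bigl(2\pi+4\arcsin\frac{u_i}2\Bigr)+(H-y_r)
    \le L+\sum u_i^3\le L+8A^4\delta^3\le L+\delta^2 .
  \]

  The path lies in the union of the rectangles, because
  $u_i\le\delta(A+a_i)$. It remains to check the slots. By~\eqref{e:taylor},
  the center of $C_j$ is at a height within $\sum u_i^2\le4A^3\delta^2$ of
  $2j$. So a point of the path at a height within $\delta^2$ of $2j$, where
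  $0<j<2r$, lies on $C_j$, at a vertical distance $v\le5A^3\delta^2$ from the
  center. Its horizontal distance from the leftmost point of $C_j$ (for even
  $j$) or from the rightmost point (for odd $j$) is
  $1-\sqrt{1-v^2}\le v^2\le\delta^2$. Its abscissa is thus at most $\delta^2$
  if $j$ is even, and at least $2+\delta(A-a_i)-\delta^2$ if $j=2i-1$. In
  neither case does it lie in the slot.
\end{proof}

\begin{lemma}\label{l:no}
  If some path from $\vs$ to $\vt$ has length at most $L+3\delta^2$, then the
  instance has a solution.
\end{lemma}
\begin{proof}
  We first cut the path at points with a vertical tangent. Let $I_i$ be the
  time interval that ends when the path first reaches height $4i$, and begins
  at the last earlier time at which it has height $4i-4$. As exceptions, $I_1$
  begins at the start of the path and $I_r$ ends at its end. These intervals
  occur in order. During $I_i$ the path stays in $R_i$ and crosses height
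  $4i-2$, and at both ends of $I_i$ its abscissa $x$ is at most $\delta^2$.

  Let $\tau_{2i-1}$ maximize $x$ over $I_i$. For $0<i<r$, let $\tau_{2i}$
  minimize $x$ over $[\tau_{2i-1},\tau_{2i+1}]$. These extrema are attained in
  the interior of their intervals, so the tangent is vertical there. Let
  $\tau_0$ and $\tau_{2r}$ be the first and last time of the path. The walls
  and slots give
  \[
    0\le x(\tau_{2i})\le\delta^2,\qquad
    \delta(A-a_i)-\delta^2\le x(\tau_{2i-1})-2\le\delta(A+a_i).
  \]
  Define $u_i=\max\{x(\tau_{2i-1})-2,\ \delta(A-a_i)\}$, and write
  $u_i=\delta(A+z_i)$. Then $z_i$ is a real number with $|z_i|\le a_i$. Put
  $Z=\sum z_i$. Let $\ell_j$, $w_j$ and $h_j$ be the quantities of
  Lemma~\ref{l:swerve} for the subpath from $\tau_{j-1}$ to $\tau_j$. We have
  \[
    0\le u_i-2\delta^2\le w_j\le u_i\qquad\text{for } j\in\{2i-1,2i\}.
  \]

  We now consider the lengths. Summing $\ell_j\ge\pi+w_j$ over all $j$ gives
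  $L+3\delta^2\ge L+2\delta Z-4r\delta^2$, and so
  \begin{equation}\label{e:length}
    Z\le3A\delta .
  \end{equation}

  Next we consider the heights. As every $\ell_j$ is at least $\pi$, every
  $\ell_j$ is at most $\pi+\xi$, where $\xi=3A^2\delta$. Lemma~\ref{l:swerve}
  gives $h_j\le2+3\sqrt\xi\le2+1/(4r)$. The $2r$ numbers $h_j$ add up to
  $H\ge4r-1/2$, so each of them is at least $1$. The last part of
  Lemma~\ref{l:swerve} therefore applies to all subpaths, and
  with~\eqref{e:taylor} it yields
  \[
    H\ge\sum2\sqrt{4-u_i^2}\ge4r-\frac12\sum u_i^2-\frac18\sum u_i^4 .
  \]
  We substitute the value of $H$, together with
  $\sum u_i^2=\delta^2(rA^2+2AZ+\sum z_i^2)$ and
  $\sum u_i^4\le16A^5\delta^4$, and obtain
  \begin{equation}\label{e:height}
    0\le\sum(a_i^2-z_i^2)\le2AZ+4A^5\delta^2\le2A(Z+\delta).
  \end{equation}

  By~\eqref{e:length} and~\eqref{e:height}, we have $|Z|\le3A\delta$ and
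  \[
    \sum(a_i-|z_i|)\le\sum(a_i^2-z_i^2)\le8A^2\delta .
  \]
  Round each $z_i$ to a nearest element of $\{-a_i,a_i\}$. The sum of the
  rounded values is an integer of absolute value at most
  $3A\delta+8A^2\delta<1$, so it is zero.
\end{proof}

\section{Assembling the results}

We can now answer both questions from the introduction.

\begin{theorem}\label{t:upper}
  Let $P$ be a simple polygon with $n$ vertices, and let $\vs$ and $\vt$ be
  configurations in $P$, all given by $m$-bit rational numbers.
  \begin{itemize}
  \item[(i)] In time polynomial in $n$ and $m$, we can decide whether $P$
    contains a path of curvature at most one from $\vs$ to $\vt$, and
    construct one if it does.
  \item[(ii)] If such a path exists and $0<\eps\le1$, we can construct one of
    length at most $(1+\eps)\opt$ in time polynomial in $n$, $m$ and~$1/\eps$.
  \end{itemize}
\end{theorem}
\begin{proof}
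  For~(i), apply Lemma~\ref{l:bk}(i) with $k=K$. If it reports that there is
  no path with at most $K$ pieces, then by Proposition~\ref{p:pieces} there is
  no path at all.

  For~(ii), let $M$ be as in Proposition~\ref{p:graph}, and apply
  Lemma~\ref{l:bk}(ii) with $\ell=M/\eps$. If it returns a path, we are done.
  Otherwise $\opt>M/\eps$. We then construct $G_\Delta$ for each of the $O(m)$
  powers of two $\Delta$ between $1$ and $K(\diam P+2\pi)$, find a lightest
  walk from $\vs$ to $\vt$ among all these graphs, and concatenate the paths
  attached to its edges. One of the values tried satisfies
  \[
    \frac{\eps\,\opt}{2M}<\Delta\le\frac{\eps\,\opt}{M}.
  \]
  By Proposition~\ref{p:graph}, the resulting path has length at most
  $\opt+M\Delta\le(1+\eps)\opt$.
\end{proof}

\begin{theorem}\label{t:lower}
  Given a simple polygon, two configurations and a rational number $\ell$, it
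  is NP-hard to decide whether the configurations are joined by a path of
  curvature at most one and length at most $\ell$. This holds even for
  monotone orthogonal polygons. Unless $\mathrm{P}=\mathrm{NP}$, no Turing
  machine approximates $\opt$ within a factor $1+\eps$ in time polynomial in
  $n$, $m$ and $\log(1/\eps)$.
\end{theorem}
\begin{proof}
  From an instance of \textsc{Partition} we can compute in polynomial time
  the polygon of the previous section, and a rational number $\ell$ between
  $L+\delta^2$ and $L+2\delta^2$. By Lemmas~\ref{l:yes} and~\ref{l:no}, a path
  of length at most $\ell$ exists if and only if the instance has a solution.
  Moreover, these lemmas leave a gap of $2\delta^2$ between the two cases,
  while $L+3\delta^2<10r$. An approximation with $\eps=\delta^2/(20r)$
  therefore tells the cases apart, and for this value
  $\log(1/\eps)=O(\log A)$.
\end{proof}

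\end{document}
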